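\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\disc}{disc}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
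\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title[Elliptic curves with a point of order two]{Almost all elliptic curves
with a point of order two have no other integral point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When the elliptic curves $y^2=x^3+ax^2+bx$ are ordered by height, we prove that
the average number of integral points other than $(0,0)$ is zero. The same is
true of the quartic twists $y^2=x^3+bx$, for which we save a power in every
moment. The proofs are unconditional. They combine the reduction theory of
pairs of binary quadratic forms, a sieve by primes $p$ for which $p^2-1$ is
smooth, a zero density estimate, and a gap principle linking the solutions of
neighbouring binomial Thue equations.
\end{abstract}

\subjclass[2020]{11G05 (11D25, 11D45, 11N36)}

\maketitle

\setcounter{tocdepth}{1}
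\tableofcontents

\section{Introduction}

This paper is concerned with the scarcity of integral points on elliptic curves
over $\Q$ that have a rational point of order two. Any such curve has a model
\begin{equation}\label{eq:family}
E_{a,b}:y^2=x^3+ax^2+bx,
\end{equation}
with $a,b\in\Z$ and $b(a^2-4b)\neq0$. For $H\geq2$, we put
\[
\cF(H)\coloneqq\{(a,b)\in\Z^2:|a|\leq H,\ |b|\leq H^2,\ b(a^2-4b)\neq0\},
\]
so that $\#\cF(H)\sim4H^3$. We also study the curves $E_b\coloneqq E_{0,b}$,
which make up the quartic twist family with $j$-invariant $1728$. Write
$E_{a,b}(\Z)$ for the set of integer solutions to \eqref{eq:family}. It always
contains $(0,0)$, and so we work with
\[
E_{a,b}^*(\Z)\coloneqq E_{a,b}(\Z)\setminus\{(0,0)\}.
\]

In any reasonable family of elliptic curves, the average number of integral
points is expected to be zero once the obvious points have been removed.
Alp\"oge \cite{Alpoge} has shown that the average is bounded in the family of
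all elliptic curves, and also in the quartic twist family. Alp\"oge and Ho
\cite{AH} have bounded the second moment in the family of all curves, and the
average in two families with marked points. They observe that their method does
not extend to curves with a marked point of order two. In fact the $2$-Selmer
group of \eqref{eq:family} has unbounded average size, by work of Klagsbrun and
Lemke Oliver \cite{KLO}, and we know of no previous proof that
$\#E_{a,b}(\Z)$ is even bounded on average.

More is known for quadratic and cubic twists. Chan has proved that almost all
congruent number curves have no non-torsion integral point \cite{Chan1}, and
that almost all of the curves $y^2=x^3+kD^2$, for a fixed non-square $k$, have
no integral point \cite{Chan2}. Browning and Chan \cite{BC} treat the quadratic
twists of any elliptic curve, assuming a weak form of the Hall--Lang conjecture
when there is exactly one rational point of order two. (See Choi \cite{Choi}
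for further work on moments.) The arguments in \cite{BC,Chan1,Chan2} remove
much of the twisting parameter from the discriminant of a binary form, a step
that is not available for a typical member of our two families.

Our first result confirms the expectation for the family \eqref{eq:family}.

\begin{theorem}\label{t:main}
For any $\ve>0$, we have
\[
H^{\frac52}\ll\sum_{(a,b)\in\cF(H)}\#E_{a,b}^*(\Z)
\ll_\ve\frac{H^3}{(\log H)^{\frac12-\ve}}.
\]
In particular, $E_{a,b}(\Z)=\{(0,0)\}$ for almost all $(a,b)$.
\end{theorem}

By Harron and Snowden \cite{HS}, almost all elliptic curves with non-trivial
torsion, ordered by naive height, have torsion subgroup of order two. On
translating the point of order two to the origin, we deduce that almost all
curves with non-trivial torsion have no integral point of infinite order on
their minimal short Weierstrass model.

For quartic twists we can save a power, and handle all moments.

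\begin{theorem}\label{t:twist}
There is an absolute constant $\delta>0$ such that, for any integer $k\geq1$,
\[
N^{\frac34}\ll\sum_{0<|b|\leq N}\#E_b^*(\Z)^k\ll_k N^{1-\delta}.
\]
\end{theorem}

Our $\delta$ is very small, and in both theorems we expect the lower bound to
be closer to the truth. Theorem \ref{t:twist} is essentially equivalent to the
following statement about the quartic equations studied by Ljunggren
\cite{Ljunggren}, which also enters the proof of Theorem~\ref{t:main}.

\begin{theorem}\label{t:ljung}
There is an absolute constant $\delta>0$ such that only $O(N^{1-\delta})$ pairs
$(d,e)\in\Z^2$ with $0<|de|\leq N$ admit a solution of
\begin{equation}\label{eq:ljung}
v^2-du^4=e
\end{equation}
in integers $u,v$ with $u\neq0$.
\end{theorem}

For example, $v^2+1=pu^4$ is insoluble for almost all primes $p\equiv1\bmod4$,
although the negative Pell equation is soluble for every one of them.

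We now describe the proofs. A point of $E_{a,b}^*(\Z)$ has $x=du^2$, for some
factorisation $b=de$. For given $d$ and $e$, finding such points amounts to
finding squares among the solutions of a Pell equation. These solutions can be
exponentially large, and so cannot be counted directly. Our treatment depends
on the size of $e$.

When $e$ is large, we sift by primes $p$ for which $p^2-1$ divides one fixed
integer $M$. Modulo all of these primes at once, an orbit under the unit group
has only $O(M)$ elements, and the gain from the sieve outweighs this loss. The
size of the solutions plays no role. The construction of $M$ is due in essence
to Erd\H{o}s \cite{Erdos}. Moduli of this kind have been applied to a fixed
finitely generated group in \cite{AHL,OPS,SS}, and they underlie Poonen's
heuristic for the Mordell--Weil sieve \cite{Poonen}. In our setting the unit
group varies with $d$, and the main task is to find an equidistributed set to
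sift. For quartic twists this is done with Hecke characters. For
Theorem~\ref{t:main} we attach to each point a pair of binary quadratic forms
with a marked vector. This is a variant of a correspondence of Mordell
\cite[Chapter~25]{Mordell}, which is similarly combined with reduction theory
and a division into ranges in \cite{BC,Chan1}.

When $e$ is small, there are too few orbits for this sieve to be effective. In
Theorem~\ref{t:main} we then use local conditions at the primes dividing $d$,
which is why we only save a power of $\log H$. For quartic twists a second
descent leads to a very good approximation to a fourth root. We shall show that
only boundedly many neighbouring fourth roots can have such approximations of
comparable logarithmic height. The argument follows the classical pattern of
Siegel's lemma, Schwarz's lemma and a Wronskian, with interpolation points that
belong to different equations.

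\section{Main estimates and moments}\label{s:main}

Let $(x,y)\in E_{a,b}^*(\Z)$. Then $x\neq0$, so $x=du^2$ with $d$ square-free
and $u\geq1$. The equation \eqref{eq:family} forces $y=duv$ for some $v\in\Z$,
whence $dv^2=d^2u^4+adu^2+b$. It follows that there is an integer $e$ with
\begin{equation}\label{eq:descent}
b=de,\qquad v^2=du^4+au^2+e.
\end{equation}
When $a=0$ this is \eqref{eq:ljung}. We say that $(d,e)$ is \emph{soluble} if
\eqref{eq:ljung} has an integer solution with $u\geq1$. The next two results
will be established in Sections \ref{s:small} and \ref{s:large}.

\begin{prop}\label{p:small}
For each $\theta\in(0,1)$ there exists $\delta>0$ such that there are
$O_\theta(N^{1-\delta})$ soluble pairs $(d,e)$ with $d$ square-free,
$1<d\leq N^{1-\theta}$ and $0<|e|\leq N/d$.
\end{prop}

\begin{prop}\label{p:large}
There is an absolute constant $\theta\in(0,1)$ such that, uniformly for
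$0<|e|\leq N^\theta$, there are $O(N^{1-2\theta})$ square-free
$d\in(N^{1-\theta},N]$ for which $(d,e)$ is soluble.
\end{prop}

To pass from counting curves to counting points we use a pointwise bound.

\begin{lemma}\label{l:pointwise}
We have $\#E_{a,b}(\Z)\ll_\ve(|a|+|b|)^\ve$ for any $\ve>0$.
\end{lemma}

\begin{proof}
Helfgott and Venkatesh \cite{HV} show that an integral short Weierstrass
equation of discriminant $\Delta$ and rank $r$ has
$O(c^{\omega(\Delta)+r}(\log|\Delta|)^2)$ integral points, for an absolute
constant $c$. The map $(x,y)\mapsto(9x+3a,27y)$ takes $E_{a,b}$ to such an
equation, and descent by $2$-isogeny gives $r\ll\omega(\Delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ljung} and the upper bound in Theorem
\ref{t:twist}]
We count soluble pairs with $d$ square-free and $0<|de|\leq N$, taking
$v\geq0$. If $d<0$ then $u\leq(N/d^2)^{1/4}$ and $v\leq(N/|d|)^{1/2}$, which
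gives $O(N^{3/4}\log N)$ pairs. If $d=1$ then $n=v-u^2$ satisfies
$0<|n|\leq N^{1/2}$ and $u^2\leq N/|n|$, which gives $O(N^{3/4})$ pairs. The
pairs with $d>1$ are covered by Propositions \ref{p:small} and \ref{p:large}.
Hence there is an absolute constant $\delta_0>0$ such that
$E_b^*(\Z)\neq\varnothing$ for only $O(N^{1-\delta_0})$ integers $b$ with
$0<|b|\leq N$. Lemma~\ref{l:pointwise} now gives the upper bound in
Theorem~\ref{t:twist}, with $\delta=\delta_0/2$.

Any solution of \eqref{eq:ljung} with $u\neq0$ produces the point
$(du^2,duv)\in E_{de}^*(\Z)$, whether or not $d$ is square-free. Thus
Theorem~\ref{t:ljung} follows from the divisor bound.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \ref{t:main} and
\ref{t:twist}]
The point $(d,dv)$ lies on $E_{a,b}$ when $b=d(v^2-d-a)$, and the curve and the
point together determine $(a,d,v)$ if $d\neq0$. For Theorem~\ref{t:main} we
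take $d,v\geq1$ and $|a|,d,v^2\leq H/3$, noting that at most three values of
$a$ give a singular curve for each $(d,v)$. For Theorem~\ref{t:twist} we take
$a=0$ and $1\leq d,v^2\leq N^{1/2}$, with $d\neq v^2$.
\end{proof}

We shall twice need the following elementary bound, which is readily checked
for prime powers. If $n\neq0$ and $s^2$ is the largest square dividing $n$,
then
\begin{equation}\label{eq:roots}
\#\{x\bmod m:x^2\equiv n\bmod m\}\leq2^{\omega(m)+1}s.
\end{equation}

\section{Sieve input}\label{s:sieve}

For a set of primes $\cP$, we write $\langle\cP\rangle$ for the set of
square-free positive integers composed of primes in $\cP$.

\begin{lemma}\label{l:primes}
There is an absolute constant $\eta\in(0,\frac12)$ such that, for all large
$X$, there exist a finite set $\cP$ of primes $p\geq11$ and an even integer
$M>0$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
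\item We have $p^2-1\mid M$ for all $p\in\cP$. Moreover, $M=X^{o(1)}$ and
$\#\cP/\log X\to\infty$, as $X\to\infty$.
\item If $\cP'\subseteq\cP$ and $\#\cP'\geq\frac12\#\cP$, then
\[
\sum_{q\in\langle\cP'\rangle,\ q\leq X}2^{-\omega(q)}\geq X^{\eta/2}.
\]
\item There is a set $\cQ\subseteq\langle\cP\rangle\cap[1,X]$, with
$\sum_{q\in\cQ}q^{-1}\leq X^{-1/2}$, such that any integer divisible by at
least half of the primes in $\cP$ has a divisor in $\cQ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $z=(\log X)^{1+\eta}$, and let $\cP$ consist of the primes $p\in(z/2,z]$
for which $p^2-1$ has no prime factor exceeding $z^{1-\eta}$. Any other prime
in this interval has the form $m\ell\pm1$, with $\ell$ prime and
$m\leq2z^\eta$. By the standard upper bound sieve for pairs of primes, the
number of these is
\[
\ll\sum_{m\leq2z^\eta}\frac{z}{\phi(m)(\log z)^2}\ll\frac{\eta z}{\log z}
\]
for large $z$, with absolute implied constants. We fix $\eta$ so small that
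$\#\cP\gg z/\log z$. Let $M$ be the product, over the primes
$\ell\leq z^{1-\eta}$, of the largest power of $\ell$ not exceeding $z^2$. Then
$\log M\ll z^{1-\eta}=(\log X)^{1-\eta^2}$, and (i) follows.

Let $k=\lfloor\log X/\log z\rfloor$, and let $\cQ$ be the set of products of
$k$ distinct primes in $\cP$. Since
$\#\cP'/k\gg z/\log X=z^{\eta/(1+\eta)}$, the sum in (ii) is at least
\[
2^{-k}\binom{\#\cP'}{k}\geq\left(\frac{\#\cP'}{2k}\right)^k
\geq X^{\eta/(1+\eta)-o(1)}.
\]
Finally $\sum_{p\in\cP}p^{-1}\leq1$, so that
$\sum_{q\in\cQ}q^{-1}\leq1/k!=X^{-1/(1+\eta)+o(1)}$. This proves (iii).
\end{proof}

We use Selberg's sieve in the following form \cite[Theorem~6.4]{IK}.

\begin{lemma}\label{l:selberg}
Let $\cA$ be a countable set carrying non-negative weights with finite sum, and
let $\cP'$ be a finite set of primes. For each $p\in\cP'$ let
$\cA_p\subseteq\cA$ and $0<g(p)<1$, and extend $g$ multiplicatively. Suppose
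that $\bigcap_{p\mid q}\cA_p$ has weight $g(q)V+r_q$, for each
$q\in\langle\cP'\rangle$. Then, for any $X\geq1$, the elements lying in no
$\cA_p$ have total weight at most
\[
\frac VL+\sum_{q\in\langle\cP'\rangle,\ q\leq X^2}3^{\omega(q)}|r_q|,
\qquad\text{where}\quad
L\coloneqq\sum_{q\in\langle\cP'\rangle,\ q\leq X}\ \prod_{p\mid q}
\frac{g(p)}{1-g(p)}.
\]
\end{lemma}

\begin{lemma}\label{l:box}
Let $\cB\subset\Z^3$ be a product of three intervals, each containing at least
$X^7$ integers. Let $\cP'$ be a finite set of odd primes. For $p\in\cP'$, let
$\Omega_p\subset\F_p^3$ have $g(p)p^3$ elements, where $0<g(p)\leq\frac12$.
Then $O(\#\cB/L)$ elements of $\cB$ avoid $\Omega_p$ modulo $p$ for every
$p\in\cP'$.
\end{lemma}

\begin{proof}
A residue class modulo $q\leq X^2$ contains $q^{-3}\#\cB(1+O(qX^{-7}))$
elements of $\cB$. Hence Lemma~\ref{l:selberg} applies with $V=\#\cB$ and
$r_q\ll qX^{-7}\#\cB$. As $3^{\omega(q)}\leq q$, the remainders contribute
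$O(\#\cB/X)$. This is satisfactory, since $L\leq X$.
\end{proof}

\section{Integral points on quartic twists with small $d$}\label{s:small}

\subsection{Preliminaries}

We need to count ideals in ray classes of $\Q(\sqrt d)$ when their norm is only
a small power of $d$. The next result makes this possible for most $d$. We put
$\kappa=10^{-10}$.

\begin{lemma}\label{l:Lbound}
Let $\nu\in(0,1)$. There is a set $\cE$ of positive integers, with
$\sum_{d\in\cE}d^{-1}\ll_\nu N^{-\nu}$, that has the following property. Let
$d\notin\cE$ be square-free with $1<d\leq N$, and let $\chi$ be a ray class
character of $\Q(\sqrt d)$ modulo a positive integer $q\leq N^\nu$. Then
\[
L(1-\kappa+it,\chi)\ll_\nu N^{5\nu}(1+|t|)^2\qquad(t\in\R).
\]
\end{lemma}

\begin{proof}
Passing to the underlying primitive character costs a factor of at most
$4^{\omega(q)}\ll N^\nu$. By automorphic induction, the primitive $L$-function
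is either $L(s,\pi)$ for a cuspidal representation $\pi$ of $\GL_2$ over $\Q$,
or a product of two such $L$-functions for $\GL_1$. Each $\pi$ that occurs has
central character of finite order, archimedean parameters in $\{0,1\}$, and
conductor $f$ dividing $4dq^2$. It will suffice to prove that
\begin{equation}\label{eq:Lpi}
L(1-\kappa+it,\pi)\ll_\nu N^{2\nu}(1+|t|).
\end{equation}
By the convexity bound, the left hand side is $O(f^{1/2}(1+|t|)^{1/2})$. We may
therefore assume that $f>N^{4\nu}$ and $|t|\leq f$. In particular $L(s,\pi)$ is
entire.

Call a representation $\pi$ of the above kind \emph{exceptional} if $L(s,\pi)$
has a zero with $\Re s>1-2\kappa$ and $|\Im s|\leq f+2$. If $\pi$ is not
exceptional, the Borel--Carath\'eodory theorem gives $\log L(s,\pi)\ll\log f$
on the disc with centre $2+it$ and radius $1+\frac32\kappa$. Hadamard's three
circles theorem, with radii $\frac12$, $1+\kappa$ and $1+\frac32\kappa$, then
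gives $\log L(1-\kappa+it,\pi)\ll(\log f)^c$ for an absolute constant $c<1$.
Since $f\leq4N^3$, we obtain \eqref{eq:Lpi}.

Thorner and Zaman \cite[Theorem~1.2]{TZ} have shown that the $L$-functions of
the cuspidal representations of $\GL_m$ over $\Q$, with finite order central
character and analytic conductor at most $Q$, have in total
$O_m((QT)^{10^7m^4(1-\sigma)})$ zeros with $\Re s>\sigma$ and $|\Im s|\leq T$.
Here $Q,T\geq1$ and $0\leq\sigma\leq1$. Hence there are $O(F^{1/10})$
exceptional $\pi$ of conductor at most $F$.

The conditions $f\mid4dq^2$ and $f>N^{4\nu}$ imply that
$\gcd(d,f)\geq\frac14f^{1/2}$. We let $\cE$ be the set of $d\leq N$ that
satisfy this inequality for the conductor $f>N^{4\nu}$ of some exceptional
$\pi$. Summing dyadically over these conductors, we find that
\[
\sum_{d\in\cE}\frac1d\ll\log N\sum_f\frac{\tau(f)}{f^{1/2}}\ll_\nu N^{-\nu}.
\qedhere
\]
\end{proof}

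\subsection{Proof of Proposition \ref{p:small}}

Let $\nu=\theta\kappa/10$, and allow implied constants to depend on $\theta$.
We may assume that $N$ is large. The pairs with $d\in\cE$ contribute
$O(N^{1-\nu})$. Fix a square-free $d\notin\cE$ with $1<d\leq N^{1-\theta}$, and
put $Y=N/d\geq N^\theta$. Let $K=\Q(\sqrt d)$ have class number $h$ and
fundamental unit $\epsilon_K$.

We apply Lemma~\ref{l:primes} with $X=N^{\nu/2}$, and set
$\cP'=\{p\in\cP:p\nmid d\}$. Since $\omega(d)\ll\log N$, we have
$\#\cP'\geq\frac12\#\cP$. Each $p\in\cP'$ is unramified in $K$, so the exponent
of $(\cO_K/p)^\times$ divides $p^2-1$. Thus $\epsilon_K^M\equiv1\bmod p$. The
set that we shall sift is
\[
\cA\coloneqq(\cO_K\setminus\{0\})/\langle\epsilon_K^M\rangle,
\qquad\text{with weights}\quad w(\alpha)=\exp(-|\Nm\alpha|/Y).
\]
Elements of $\cA$ have well-defined norms, and well-defined residues modulo any
$q\in\langle\cP'\rangle$.

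Let $q\in\langle\cP'\rangle$ with $q\leq N^\nu$. Put
$\Phi(q)=\#(\cO_K/q)^\times$ and let $\beta\in\cO_K\setminus\{0\}$ be coprime
to $q$. We detect the condition $\alpha\equiv\beta\bmod q$ by characters of
$(\cO_K/q)^\times$. Every non-zero principal ideal has $2M$ generators in
$\cA$, and on summing over them we see that only the characters trivial on
$\cO_K^\times$ contribute. Each of these extends in $h$ ways to the ray class
group modulo $q$, and the average of the extensions vanishes on non-principal
ideals. Hence
\[
\sum_{\substack{\alpha\in\cA\\ \alpha\equiv\beta\bmod q}}w(\alpha)
=\frac{2M}{h\Phi(q)}\sum_\chi\overline\chi(\beta\cO_K)\cdot
\frac1{2\pi i}\int_{(2)}L(s,\chi)\Gamma(s)Y^s\,ds,
\]
where $\chi$ runs over the ray class characters modulo $q$, of which there are
at most $h\Phi(q)$. We move the contour to $\Re s=1-\kappa$. Only the principal
character gives a pole, and Lemma~\ref{l:Lbound} yields
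\begin{equation}\label{eq:equi}
\sum_{\substack{\alpha\in\cA\\ \alpha\equiv\beta\bmod q}}w(\alpha)
=\frac V{q^2}+O(MN^{5\nu}Y^{1-\kappa}),
\end{equation}
where $V=2MYh^{-1}\operatorname{Res}_{s=1}\zeta_K(s)\ll MY\log N$.

For $p\in\cP'$, let $\cA_p$ consist of the $\alpha\equiv s+t\sqrt d\bmod p$
such that $t$ is a quadratic non-residue and $s^2\not\equiv dt^2\bmod p$. These
make up a proportion $g(p)$ of the classes modulo $p$, where
\[
\frac13\leq\frac{(p-1)(p-2)}{2p^2}\leq g(p)\leq\frac12.
\]
By \eqref{eq:equi}, we may apply Lemma~\ref{l:selberg} with
$r_q\ll q^2MN^{5\nu}Y^{1-\kappa}$. Moreover $L\geq X^{\eta/2}$, by
Lemma~\ref{l:primes}(ii). The elements lying in no $\cA_p$ therefore have total
weight
\[
\ll MYN^{-\nu\eta/4}\log N+MN^{9\nu}Y^{1-\kappa}\ll YN^{-\nu\eta/5}.
\]

If $(d,e)$ is soluble and $0<|e|\leq Y$, then $\alpha=v+u^2\sqrt d$ has norm
$e$ and weight $\gg1$, and it lies in no $\cA_p$. Thus there are
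$O(YN^{-\nu\eta/5})$ such $e$. Summing over $d$ proves the proposition, with
$\delta=\nu\eta/6$. \qed

\section{Integral points on quartic twists with large $d$}\label{s:large}

In this section we prove Proposition~\ref{p:large}. We take $\theta>0$ to be
small and $N$ to be large in terms of all the parameters introduced below.
Implied constants in exponents, as in $N^{O(\theta)}$, are absolute. Fix $e$
with $0<|e|\leq N^\theta$. By a \emph{solution} we mean a triple of positive
integers $(d,u,v)$ satisfying \eqref{eq:ljung}, with $d\in(N^{1-\theta},N]$
square-free. Note that \eqref{eq:ljung} forces $|v|\asymp d^{1/2}u^2$ in this
range.

\subsection{Binomial equations associated to integral points}

Let $K=\Q(\sqrt e)$, and put $\iota=0$ if $K=\Q$ and $\iota=1$ otherwise. Given
a positive integer $Z\leq N^{1/4}$, a \emph{block} is a subset of $\cO_K^2$ of
the shape
\[
\{(\mu_1+z,\mu_2+\iota z):z\in\Z,\ 0\leq z<Z\}.
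\]

\begin{lemma}\label{l:factor}
To each solution one can attach non-zero $\mu_1,\mu_2,\xi_1,\xi_2\in\cO_K$,
with $\mu_1\neq\mu_2$ and $\mu_1\mu_2\in d\cdot(\Q^\times)^2$, such that the
following hold in every embedding $K\to\C$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|\mu_1\mu_2|\leq N^{1+O(\theta)}$, $|\mu_1|\geq N^{1/2-O(\theta)}$ and
$|\mu_2|\geq1$, with $|\mu_2|\geq N^{1/2-O(\theta)}$ if $\iota=1$;
\item $|\xi_1|,|\xi_2|\leq u^{1/2}N^{1/8+O(\theta)}$;
\item $|\mu_1\xi_1^4/(\mu_2\xi_2^4)-1|\leq u^{-2}N^{-1/2+O(\theta)}$.
\end{enumerate}
The pairs $(\mu_1,\mu_2)$ that arise are covered by $N^{1+O(\theta)}/Z$ blocks.
\end{lemma}

\begin{proof}
Factor the ideals
\[
(v+\sqrt e)=\mathfrak m_1\mathfrak x_1^4,\qquad
(v-\sqrt e)=\mathfrak m_2\mathfrak x_2^4
\]
in $\cO_K$, with $\mathfrak m_1,\mathfrak m_2$ free of fourth powers. The
products $\mathfrak m_1\mathfrak m_2$ and $\mathfrak x_1\mathfrak x_2$ are
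generated by positive integers $m$ and $x$, with $mx^4=du^4$. As $d$ is
square-free, we have $x\mid u$. A prime ideal not dividing $2e$ is unramified
and divides at most one of $v\pm\sqrt e$, so it divides $m$ and $d$ to the same
power. It follows that $d\leq m\leq(2e)^6d$. In both cases below we will have
\[
\frac{\mu_1\xi_1^4}{\mu_2\xi_2^4}=\frac{v+\sqrt e}{v-\sqrt e},
\]
which gives (iii).

Suppose that $K=\Q$. Let $\mu_j,\xi_j$ be the positive generators of
$\mathfrak m_j,\mathfrak x_j$, with the sign of $\sqrt e$ chosen so that
$\mu_1\geq\mu_2$. Then $\mu_1\mu_2=m$ and (i) holds. Part (ii) follows from
$\xi_1\xi_2\leq u$ and $(\xi_2/\xi_1)^4\asymp\mu_1/\mu_2$. For each
$\mu_2\leq N^{1/2+O(\theta)}$ we need $N^{1+O(\theta)}/(\mu_2Z)+1$ blocks,
which is satisfactory.

Suppose that $K\neq\Q$, so that $x=\Nm\mathfrak x_1$. By Minkowski's theorem
there is a non-zero $\xi_1\in\mathfrak x_1$ whose conjugates are
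$O(|e|^{1/4}x^{1/2})$. The integral ideal $\xi_1\mathfrak x_1^{-1}$ divides its
norm $c$, and $1\leq c\ll|e|^{1/2}$. Hence
\[
\mu_1\coloneqq c^4(v+\sqrt e)/\xi_1^4
\]
lies in $\cO_K$. Let $\xi_2,\mu_2$ be the conjugates of $\xi_1,\mu_1$. Since
$|\xi_1\xi_2|=cx$, we have $|\xi_j|=x^{1/2}N^{O(\theta)}$ and
$\mu_1\mu_2=c^4m$. Thus $|\mu_j|=N^{1/2+O(\theta)}$, and (i) and (ii) hold. In
the usual integral basis $1,\gamma$ of $\cO_K$, the coordinates of $\mu_1$ are
at most $N^{1/2+O(\theta)}$ in size. Splitting the range of the first
coordinate into intervals of length $Z$ gives the required blocks.

In either case, $\mu_1=\mu_2$ would make $d$ a square, which it is not.
\end{proof}

\subsection{A gap principle}

The next result compares solutions that belong to different values of $d$.

\begin{lemma}\label{l:gap}
There are absolute constants $\rho>0$, $\lambda\in(0,\frac14)$ and $n\geq1$
such that the following holds whenever $\theta\leq\rho$ and
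$Z=\lfloor N^\lambda\rfloor$. For any $U\geq N^{9/10}$, each block contains
fewer than $16n$ pairs $(\mu_1,\mu_2)$ attached to solutions with
$U<u\leq U^{1+\rho}$.
\end{lemma}

\begin{proof}
Let $1/\rho$ be a large integer, and put $n=10\rho^{-2}$ and $\lambda=\rho/n$.
Define the positive integers
\[
T=\left\lceil\frac{\rho\log U}{\log N}\right\rceil,\qquad J=(1-\rho)nT.
\]
Then
\begin{equation}\label{eq:sizes}
N^{T-1}\leq U^\rho\leq N^T\leq U^2,\qquad
(6Z)^{nT}\leq N^{2\rho T}\leq U^{4\rho}.
\end{equation}
In particular, factors such as $N^{O(\theta)}$, $J$ and $(2Z)^J$ are all at
most $U^{O(\rho)}$.

Suppose that a block contains $16n$ of the pairs in question, and let
$(\mu_1,\mu_2)$ be one of them. Put $\mu_1(z)=\mu_1+z$ and
$\mu_2(z)=\mu_2+\iota z$. Our pairs are then $(\mu_1(z_j),\mu_2(z_j))$, for
distinct integers $z_j$ with $|z_j|<Z$. Let $\xi_{1j},\xi_{2j}$ be the
corresponding numbers from Lemma~\ref{l:factor}. For each embedding of $K$,
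part (i) of that lemma allows us to fix a holomorphic branch
\[
\psi(z)=\left(\frac{\mu_2(z)}{\mu_1(z)}\right)^{1/4}
\]
on the disc $|z|\leq N^{2/5}$, where it satisfies $|\psi(z)|\leq N^{O(\theta)}$.
By part (iii), we have
\begin{equation}\label{eq:approx}
\frac{\xi_{1j}}{\xi_{2j}}=\zeta_j\psi(z_j)(1+\epsilon_j),\qquad
\zeta_j^4=1,\qquad|\epsilon_j|\leq U^{-2}N^{-1/2+O(\theta)}.
\end{equation}
There are at most two embeddings. Hence, after discarding all but $n$ of the
pairs and changing the branches, we may assume that $\zeta_j=1$ for
$1\leq j\leq n$ in every embedding.

\medskip
\noindent\emph{The auxiliary polynomials.}
In every embedding, the Taylor series of $\psi(z)/\psi(z_j)$ at $z_j$ is the
image of
\[
G_j(z)=\left(1+\frac{\iota(z-z_j)}{\mu_2(z_j)}\right)^{1/4}
\left(1+\frac{z-z_j}{\mu_1(z_j)}\right)^{-1/4}\in K[[z-z_j]].
\]
The $k$th coefficient of $G_j$ has conjugates of size at most $k+1$. It becomes
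integral on multiplication by $(8\mu_1(z_j)\mu_2(z_j))^k$, since
$8^k\binom{\pm1/4}{k}\in\Z$. We look for $A_1,A_2\in\cO_K[z]$, of degree less
than $J$ and not both zero, such that
\begin{equation}\label{eq:system}
\xi_{2j}A_1(z)-\xi_{1j}A_2(z)G_j(z)\equiv0\bmod(z-z_j)^T
\qquad(1\leq j\leq n).
\end{equation}
These are $nT$ linear equations in $2J$ unknowns. Multiply those belonging to
$z_j$ by $(8\mu_1(z_j)\mu_2(z_j))^{T-1}$. By Lemma~\ref{l:factor} and
\eqref{eq:sizes}, the coefficients are then elements of $\cO_K$ whose
conjugates are at most $U^{1/2+O(\rho)}N^{1/8}$ in size. Expanding in an
integral basis gives a system over $\Z$, with the same ratio of equations to
unknowns, at the cost of a factor $N^{O(\theta)}$. We apply Siegel's lemma, in
which the exponent is $nT/(2J-nT)=1/(1-2\rho)$. This provides $A_1,A_2$ whose
coefficients are bounded, in every embedding, by a quantity
\[
\cH\leq U^{1/2+O(\rho)}N^{1/8}.
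\]

\medskip
\noindent\emph{The analytic estimate.}
Fix an embedding, and put $\varphi=A_1-A_2\psi$ and
$\Pi(z)=\prod_{j}(z-z_j)^T$. By \eqref{eq:approx} and \eqref{eq:system}, the
function $\varphi-\epsilon_jA_2\psi$ vanishes to order at least $T$ at $z_j$.
For $|z|=2Z$, the residue theorem therefore gives
\[
\varphi(z)=\frac1{2\pi i}\oint_{|w|=N^{2/5}}
\frac{\Pi(z)}{\Pi(w)}\frac{\varphi(w)}{w-z}\,dw
-\sum_{j=1}^n\frac{\epsilon_j}{2\pi i}\oint_{|w-z_j|=\frac12}
\frac{\Pi(z)}{\Pi(w)}\frac{A_2(w)\psi(w)}{w-z}\,dw.
\]
On the large circle we have $|\Pi(z)/\Pi(w)|\leq(6Z)^{nT}N^{-2nT/5}$ and
$|\varphi(w)|\leq U^{O(\rho)}\cH N^{2J/5}$. The first term is thus at most
\[
U^{O(\rho)}\cH N^{-2\rho nT/5}=U^{O(\rho)}\cH N^{-4T/\rho}
\leq U^{-4+O(\rho)}\cH
\]
in size. On the small circles we have $|\Pi(z)/\Pi(w)|\leq(6Z)^{nT}$,
$|w-z|\geq1$ and $|A_2(w)\psi(w)|\leq U^{O(\rho)}\cH$. We conclude that
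\begin{equation}\label{eq:phi}
|\varphi(z)|\leq U^{-2+O(\rho)}N^{-1/2}\cH
\end{equation}
for $|z|=2Z$. By Cauchy's formula, $\varphi$ and $\varphi'$ obey the same bound
on $|z|=1$.

\medskip
\noindent\emph{The Wronskian.}
Consider the polynomial
\[
W=4\mu_1(z)\mu_2(z)(A_1'A_2-A_1A_2')-(\iota\mu_1-\mu_2)A_1A_2\in\cO_K[z].
\]
Since $4\mu_1(z)\mu_2(z)\psi'=(\iota\mu_1-\mu_2)\psi$, substituting
$A_1=A_2\psi+\varphi$ leads to
\[
W=4\mu_1(z)\mu_2(z)(\varphi'A_2-\varphi A_2')-(\iota\mu_1-\mu_2)\varphi A_2.
\]
For $|z|=1$, it now follows from \eqref{eq:phi} that
\[
|W(z)|\leq U^{-2+O(\rho)}N^{1/2}\cH^2\leq U^{-1+O(\rho)}N^{3/4}
\leq U^{-1/6+O(\rho)}.
\]
This is less than $1$ if $\rho$ is small enough. Each coefficient of $W$ is
then an algebraic integer whose conjugates all lie in the open unit disc, and
so $W=0$.

If $A_1A_2\neq0$, this says that the rational function $A_1/A_2$ has
logarithmic derivative
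\[
\frac{\iota}{4(\mu_2+\iota z)}-\frac1{4(\mu_1+z)}.
\]
As $\mu_1\neq\mu_2$, the residue at $z=-\mu_1$ is $-\frac14$, which is absurd.
Hence one of $A_1,A_2$ is zero. By \eqref{eq:system} the other is divisible by
$\Pi$, which has degree $nT>J$. Thus both vanish, and we have a contradiction.
\end{proof}

\subsection{Completing the proof of Proposition \ref{p:large}}

We first count solutions with $u\leq N^{9/10}$. Here $v\ll N^{1/2}u^2$ and
$v^2\equiv e\bmod u^4$, and $(u,v)$ determines $d$. By \eqref{eq:roots}, the
number of these solutions is
\[
\ll N^\theta\sum_{u\leq N^{9/10}}\left(\frac{N^{1/2}}{u^2}+1\right)
\ll N^{9/10+\theta}.
\]

Baker \cite{Baker} has shown that the integer solutions of $y^2=F(x)$, for a
separable cubic $F\in\Z[x]$ with coefficients at most $H$ in size, satisfy
$|x|\leq\exp((10^6H)^{10^6})$. Applied to the point $(du^2,duv)$ on $E_{de}$,
this gives $\log u\leq N^{O(1)}$. Thus the remaining solutions fall into
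$O(\log N)$ ranges $U<u\leq U^{1+\rho}$, with $U\geq N^{9/10}$. The pair
$(\mu_1,\mu_2)$ determines $d$, and so Lemmas \ref{l:factor} and \ref{l:gap}
show that they account for $O(N^{1-\lambda+O(\theta)}\log N)$ values of $d$.
The proposition follows on taking $\theta$ sufficiently small. \qed

\section{Pairs of binary quadratic forms}\label{s:pairs}

\subsection{Quadratic forms associated to integral points}

We identify the form $Q=q_0x_1^2+2q_1x_1x_2+q_2x_2^2$ with the vector
$(q_0,q_1,q_2)\in\Z^3$, and similarly write $R=(r_0,r_1,r_2)$. The quantities
\[
\disc Q=q_1^2-q_0q_2,\qquad\disc R=r_1^2-r_0r_2,\qquad
[Q,R]=q_0r_2-2q_1r_1+q_2r_0
\]
are invariant under $\SL_2(\R)$. The resultant of $Q$ and $R$ is
$[Q,R]^2-4\disc Q\disc R$.

Given $P\in E_{a,b}^*(\Z)$, with $d,e,u,v$ as in \eqref{eq:descent}, we define
\[
Q_P=x_1^2-dx_2^2,\qquad R_P=u^2x_1^2+2vx_1x_2+(du^2+a)x_2^2.
\]
Then
\[
\disc Q_P=d,\qquad\disc R_P=e,\qquad[Q_P,R_P]=a,
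\]
and the resultant is $a^2-4b\neq0$. For these forms, the vector $\w=(1,0)$
solves the system
\begin{equation}\label{eq:marked}
Q(\w)=1,\qquad R(\w)\text{ is a square}.
\end{equation}
The group $\SL_2(\Z)$ acts on triples $(Q,R,\w)$ by change of basis, preserving
$Q(\w)$ and $R(\w)$. Any triple equivalent to $(Q_P,R_P,(1,0))$ determines $a$,
$b=de$ and $x(P)=dR(\w)$. It therefore arises from just one curve, and from at
most two points on it.

For a sufficiently large absolute constant $c_0\geq1$, we put
\[
\cB(B,\sigma)\coloneqq\{(q_0,q_1,q_2)\in\Z^3:
|q_0|\leq c_0B/\sigma,\ |q_1|\leq c_0B,\ |q_2|\leq c_0B\sigma\}.
\]

\begin{lemma}\label{l:reduce}
Let $(a,b)\in\cF(H)$ and $P\in E_{a,b}^*(\Z)$. Suppose that
$B\leq|d|^{1/2}<2B$, and put $C=H/B$. Then there exists
$\sigma\in\{1,2,4,\dots\}$ such that $(Q_P,R_P,(1,0))$ is equivalent to at
least $\sigma$ distinct triples $(Q,R,\w)$ with $Q\in\cB(B,\sigma)$ and
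$R\in\cB(C,\sigma)$.
\end{lemma}

\begin{proof}
We first find an element of $\SL_2(\R)$ taking $(Q_P,R_P)$ to a real pair
$(Q,R)$ with coefficients $O(B)$ and $O(C)$, respectively. Note that
$|e|\leq C^2$. If $d<0$, we arrange that $Q=|d|^{1/2}(x_1^2+x_2^2)$. The
symmetric matrix of $R$ then has trace $a|d|^{-1/2}\ll C$ and determinant $-e$,
so its entries are $O(C)$. If $d>0$, we arrange that $Q=2d^{1/2}x_1x_2$. Then
$r_1=-\frac12ad^{-1/2}\ll C$, while $r_0r_2=(a^2-4b)/(4d)$ is non-zero and
$O(C^2)$. A diagonal substitution fixes $Q$ and makes $|r_0|=|r_2|\ll C$.

In the new coordinates $\Z^2$ becomes a lattice of covolume $1$. It has a
positively oriented basis with $|\mathbf b_1|\ll\sigma^{-1/2}$ and
$|\mathbf b_2|\ll\sigma^{1/2}$, for some $\sigma\in\{1,2,4,\dots\}$. For
$0\leq j<\sigma$, the basis $\mathbf b_1,\mathbf b_2+j\mathbf b_1$ satisfies
the same bounds, and so gives a triple of the required kind. These triples are
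distinct, because no non-trivial unipotent matrix preserves a non-degenerate
binary quadratic form.
\end{proof}

\subsection{Bounding the number of marked vectors}

It is important that the following bound does not depend on $Q$.

\begin{lemma}\label{l:fibre}
Suppose that $\disc Q$, $e=\disc R$ and the resultant of $Q$ and $R$ are all
non-zero. Then \eqref{eq:marked} has $O_\ve(|e|^\ve)$ solutions $\w\in\Z^2$.
\end{lemma}

\begin{proof}
Any solution $\w$ is primitive, and so extends to a primitive zero of the
ternary form $R(x_1,x_2)-x_3^2$, which has determinant $e$. We may assume that
there is such a zero. Completing it to a suitable basis of $\Z^3$, we bring the
form into the shape $cy_1y_2+g(y_2,y_3)$, with integer coefficients. Comparing
determinants gives $c^2g(0,1)=-4e$. Apart from $\pm(1,0,0)$, each primitive
zero is
\[
\pm k^{-1}(-g(s,t),cs^2,cst),\qquad k=\gcd(g(s,t),cs),
\]
for some coprime integers $s,t$. Here $k\mid cg(0,1)$, so that $k\mid4e$.

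Thus, with $O(1)$ exceptions, we have $\w=\pm k^{-1}(f_1(s,t),f_2(s,t))$ for
fixed integral quadratic forms $f_1,f_2$. Writing $F=Q(f_1,f_2)$, we obtain
\[
F(s,t)=k^2.
\]
The form $Q$ has two distinct zeros in $\mathbb P^1(\C)$, and $R$ vanishes at
neither. Hence $Q=0$ meets the conic in four distinct points, and $F$ is a
separable quartic form. If $F$ is irreducible, the equation has
$O(4^{\omega(k)})$ coprime solutions, with an absolute implied constant, by
Bombieri and Schmidt \cite{BS}. Otherwise $F=F_1F_2$ for coprime non-constant
forms $F_1,F_2\in\Z[s,t]$, and B\'ezout's theorem gives at most four solutions
for each factorisation of $k^2$. We conclude by summing over $k\mid4e$.
\end{proof}

\section{Curves with a point of order two}\label{s:two}

In this section we establish the upper bound in Theorem~\ref{t:main}. We call
$P\in E_{a,b}^*(\Z)$ \emph{generic} if neither $d$ nor $e$ is a square.

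\subsection{Generic points}

Let $B\leq H$ and $\sigma$ run over $\{1,2,4,\dots\}$, and write $C=H/B$
throughout. A triple attached to a generic point has $q_0r_0\neq0$. In
Lemma~\ref{l:reduce} we must therefore have
\begin{equation}\label{eq:sigma}
\sigma\leq c_0\min\{B,C\},
\end{equation}
and then $\#\cB(B,\sigma)\ll B^3$ and $\#\cB(C,\sigma)\ll C^3$. Subject to
\eqref{eq:sigma}, let $\cN(B,\sigma)$ be the number of
$(Q,R)\in\cB(B,\sigma)\times\cB(C,\sigma)$ for which $\disc Q$ is not a square
and \eqref{eq:marked} is soluble. By Lemmas \ref{l:reduce} and \ref{l:fibre},
the total number of generic points on the curves in $\cF(H)$ is
\begin{equation}\label{eq:generic}
\ll_\ve\sum_BC^\ve\sum_\sigma\frac{\cN(B,\sigma)}\sigma.
\end{equation}
We give two improvements on the trivial bound $\cN(B,\sigma)\ll H^3$.

\begin{lemma}\label{l:largeC}
If $\sigma\leq C^{1/2}$, then $\cN(B,\sigma)\ll H^3C^{-\eta/30}$.
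\end{lemma}

\begin{proof}
We may assume that $C$ is large. Apply Lemma~\ref{l:primes} with $X=C^{1/14}$.
We first discard the $Q$ for which $d=\disc Q$ is divisible by at least half of
the primes in $\cP$. If $B\leq C$ there are none, since then
$\omega(d)\ll\log X$. If $B>C$, each side of $\cB(B,\sigma)$ is longer than
$X$. For $q\in\cQ$ the congruence $q_1^2\equiv q_0q_2\bmod q$ has $q^2$
solutions, and so it holds for $O(B^3/q)$ forms $Q$. By
Lemma~\ref{l:primes}(iii), we have discarded $O(H^3X^{-1/2})$ pairs.

Fix one of the remaining $Q$, and let $\cP'=\{p\in\cP:p\nmid d\}$. We may
assume that $Q$ represents $1$, so that it is equivalent to $x_1^2-dx_2^2$.
Under this equivalence the solutions of $Q(\w)=1$ become the units of norm $1$
in $\Z[\sqrt d]$. These form a group that either has order at most $4$ or is
isomorphic to $\{\pm1\}\times\Z$. The $M$th power of a unit is congruent to $1$
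modulo each $p\in\cP'$. Hence the solutions $\w$ occupy at most $2M$ classes
modulo $\prod_{p\in\cP'}p$.

Fix one of these classes. For $p\in\cP'$ we have $\w\not\equiv\mathbf0\bmod p$,
so $R\mapsto R(\w)$ is a non-zero linear form on $\F_p^3$. Let $\Omega_p$ be
the set on which its value is a quadratic non-residue. This set has density
$(p-1)/(2p)\in[\frac13,\frac12]$, and $R$ must avoid it if \eqref{eq:marked}
has a solution in our class. Each side of $\cB(C,\sigma)$ contains at least
$C^{1/2}=X^7$ integers. Lemmas \ref{l:box} and \ref{l:primes}(ii) therefore
leave $O(C^3X^{-\eta/2})$ forms $R$. Altogether we obtain
\[
\cN(B,\sigma)\ll H^3(X^{-1/2}+MX^{-\eta/2})\ll H^3C^{-\eta/30}.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:smallC}
If $C\leq H^{1/4}$, then $\cN(B,\sigma)\ll H^3(\log H)^{-1/2}$.
\end{lemma}

\begin{proof}
For an odd prime $p$, let $\Omega_p$ consist of the forms $n_p\ell^2$, where
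$n_p$ is a fixed quadratic non-residue and $\ell$ is a non-zero linear form
over $\F_p$. A form $Q$ that represents $1$ avoids $\Omega_p$, which has
density $g(p)=(p^2-1)/(2p^3)$. By \eqref{eq:sigma}, the sides of
$\cB(B,\sigma)$ have length $\gg B/C\geq H^{1/2}$. For large $H$ we may thus
apply Lemma~\ref{l:box} with $X=H^{1/15}$, taking $\cP'$ to be the set of odd
primes up to $X$. Since $g(p)=1/(2p)+O(p^{-3})$, we have $L\gg(\log H)^{1/2}$.
This leaves $O(B^3(\log H)^{-1/2})$ choices for $Q$, and there are $O(C^3)$
choices for $R$.
\end{proof}

\subsection{Exceptional points of the first kind}

Since $d$ is square-free, it is a square only when $d=1$.

\begin{lemma}\label{l:first}
The curves in $\cF(H)$ have $O(H^{5/2}\log H)$ points with $d=1$ in total.
\end{lemma}

\begin{proof}
By \eqref{eq:descent}, the integers $n_1=2u^2+a-2v$ and $n_2=2u^2+a+2v$ have
product $a^2-4b$, which is non-zero and $O(H^2)$. Thus there are
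$O(H^2\log H)$ choices for $(n_1,n_2)$. For each of them, $4u^2=n_1+n_2-2a$ is
confined to an interval of length $4H$, which leaves $O(H^{1/2})$ choices for
$u$. Finally, $(n_1,n_2,u)$ determines $a$, $b$ and $v$.
\end{proof}

\subsection{Exceptional points of the second kind}

When $e$ is a square, the form $R_P$ is reducible and we are led back to the
equation \eqref{eq:ljung}. Let $\delta$ be as in Theorem~\ref{t:ljung}.

\begin{lemma}\label{l:second}
The curves in $\cF(H)$ have $O(H^{3-\delta/3})$ points for which $e$ is a
square in total.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:pointwise}, it is enough to show that $O(H^{3-\delta/2})$
curves have such a point $P$. Write $e=f^2$ with $f\geq1$. Since $f^2\mid b$,
there are $O(H^{3-\delta/2})$ curves with $f>H^{\delta/2}$. We may therefore
assume that $f\leq H^{\delta/2}$.

We have $R_P=k\ell_1\ell_2$, for an integer $k$ and primitive integral linear
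forms $\ell_1,\ell_2$. Let $\mathbf v_j$ be a primitive zero of $\ell_j$. The
resultant of $Q_P$ and $R_P$ is then
\[
k^2Q_P(\mathbf v_1)Q_P(\mathbf v_2)=a^2-4df^2.
\]
After relabelling, $m=Q_P(\mathbf v_1)$ satisfies
\begin{equation}\label{eq:m}
0<|m|\leq3H,\qquad a^2\equiv4df^2\bmod|m|.
\end{equation}
In a basis of $\Z^2$ beginning with $\mathbf v_1$, our triple $(Q,R,\w)$ has
$q_0=m$ and $R=x_2(\pm2fx_1+r_2x_2)$. Now $\w=(w_1,w_2)$ is primitive and
$R(\w)=u^2\neq0$. The greatest common divisor of the two factors of $R(\w)$
divides $2f$, and so $w_2=ct^2$ with $c\mid2f$ and $t\neq0$. Completing the
square in $Q(\w)=1$ gives
\[
(mw_1+q_1w_2)^2-dc^2t^4=m.
\]
Thus $(dc^2,m)$ is soluble, and $|dc^2|\leq4H^2$.

Suppose that $S\leq|m|<2S$. By Theorem~\ref{t:ljung} there are
$O((H^2S)^{1-\delta})$ possibilities for $(dc^2,m)$, and hence for $(d,m)$.
There are at most $H^{\delta/2}$ choices for $f$, and then $b=df^2$ is
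determined. By \eqref{eq:roots} and \eqref{eq:m}, there remain
$O_\ve(H^{1+\delta/2+\ve}/S)$ choices for $a$. Summing over dyadic $S$ gives
$O_\ve(H^{3-\delta+\ve})$ curves, which is satisfactory.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of the upper bound in Theorem \ref{t:main}]
In view of Lemmas \ref{l:first} and \ref{l:second}, it remains to estimate
\eqref{eq:generic}. We may assume that $H$ is large and that $\ve\leq\eta/60$.
Put $C_0=(\log H)^{30/\eta}$. By Lemma~\ref{l:smallC}, the terms with
$C\leq C_0$ contribute
\[
\ll_\ve C_0^\ve H^3(\log H)^{-1/2}.
\]
When $C>C_0$ we use Lemma~\ref{l:largeC} for $\sigma\leq C^{1/2}$, and the
trivial bound for $\sigma>C^{1/2}$. These terms contribute
\[
\ll_\ve H^3\sum_{B:\ C>C_0}C^\ve\left(C^{-\eta/30}+C^{-1/2}\right)
\ll H^3C_0^{-\eta/60}=H^3(\log H)^{-1/2}.
\]
Since $\ve$ can be taken arbitrarily small, the proof is complete.
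\end{proof}

\end{document}
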